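\documentclass[10pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nn}[theorem]{}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\JJ}{\mathsf J}
\newcommand{\uX}{\underline X}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\htr}{\widehat{\mathrm{tr}}}
\newcommand{\han}{\widehat{\mathrm{an}}}
\newcommand{\cyc}{\widehat{\mathrm{cycl}}}

\title{Smooth parametrized torsion and analytic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
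We define the smooth torsion of Dwyer, Weiss and Williams for every bundle of closed manifolds and every flat vector bundle, and compare it with the analytic torsion of Bismut and Lott. The same method settles the transfer index conjecture of Bunke and Gepner. The conjecture is false, but it holds with an explicit correction term, which is annihilated by $4$ and in general not by $2$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{nn}
Reidemeister torsion has three established extensions to bundles of manifolds: the analytic torsion of Bismut and Lott \cite{BL}, the Morse theoretic torsion of Igusa and Klein \cite{Igusa}, and the smooth torsion of Dwyer, Weiss and Williams \cite{DWW}. The Cheeger--M\"uller theorem leads one to expect that they carry the same information. In \cite{BDW} Badzioch, Dorabia{\l}a and Williams built a model of smooth torsion out of Waldhausen's partitions. They obtained from it real cohomology classes, provided that the coefficients are constant and the monodromy on the homology of the fiber is unipotent.

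Every comparison theorem known to us restricts the bundle or the coefficients. The classes of \cite{BDW} are proportional to the Igusa--Klein classes \cite{BDKW}, and Ohrt \cite{Ohrt} compares these two invariants for coefficients with finite holonomy and unipotent monodromy. Puchol, Zhang and Zhu \cite{PZZ2} relate analytic and Igusa--Klein torsion for oriented unipotent bundles with constant coefficients. They allow finite holonomy when the fiber is simple and the base has finite fundamental group. The results of \cite{BisG, GoeM} need a fiberwise Morse function, and those of \cite{PY} a fiberwise transversality condition. A comparison with Igusa--Klein torsion free of such Morse theoretic assumptions was announced in \cite{Goe}.

Here we compare smooth and analytic torsion directly, with no assumption on monodromy, holonomy, orientations or Morse functions. Let $p\colon E\to B$ be a smooth bundle with closed fibers, with $E$ compact and connected. Fix a vertical metric and a horizontal distribution, and let $e$ be the resulting Euler form of the vertical tangent bundle $T^vE$. Let $F$ be a flat complex vector bundle on $E$ with a Hermitian metric, and let $H^i$ be its fiberwise cohomology with the $L^2$-metric. The analytic torsion form satisfies
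\begin{equation}\label{TRANSG}
d\TT(p;F)=\int_{E/B}e\wedge\omega(F)-\sum_i(-1)^i\omega(H^i),
\end{equation}
where $\omega$ is the Kamber--Tondeur form. We use the Chern normalization of \cite{BisG}: the forms of \cite{BL} of degrees $2k$ and $2k+1$ are multiplied by $2^{2k}(k!)^2/(2k+1)!$. For a real vector bundle $\xi$ put, as in \cite{BisG},
$$\JJ(\xi)=\frac12\sum_{j>0}\zeta'(-2j)\,\mathrm{ch}(\xi\otimes\C)^{[4j]}.$$

In Section \ref{SMOOTH} we extract from the construction of \cite{BDW} a form $\tau^s(p;F)$, defined modulo exact forms, which also satisfies (\ref{TRANSG}). If $\omega(F)$ is exact, for example if $F$ is unitary, no further choice is involved. In general one has to choose an Euler structure, just as for Reidemeister torsion \cite{Tur, BH}.
\end{nn}

\begin{theorem}\label{A}
The bundle $p$ has an Euler structure such that for every $F$
$$\TT(p;F)=\tau^s(p;F)+\rk F\int_{E/B}e\wedge\JJ(T^vE)$$
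in all positive degrees, modulo exact forms. If $\omega(F)$ is exact this holds for every Euler structure.
\end{theorem}

There is also an integral form of the problem, in which no Euler structure appears. Let $R$ be the ring of integers of a number field, and let $V$ be a local system of finitely generated $R$-modules on $E$ with metrics on its complexifications. Bunke and Gepner \cite{BG} define a class $\cyc(V)$ in the differential $K$-theory $\widehat{KR}{}^0(E)$ and a differential Becker--Gottlieb transfer $\htr$. Their \emph{transfer index conjecture} \cite[Conj.~5.3]{BG} says that $\htr\,\cyc(V)$ equals
$$\han(E;V)=\sum_i(-1)^i\cyc(R^ip_*V)+a(\TT(p;V)),$$
where $a$ is the canonical map from forms to differential cohomology.

\begin{theorem}\label{B}
For all $p$, $R$ and $V$ we have
\begin{equation}\label{TIC}
\han(E;V)-\htr\,\cyc(V)=a\Big(\rk V\int_{E/B}e\wedge\JJ(T^vE)\Big).
\end{equation}
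This element is annihilated by $4$. For $R=V=\Z$ it has order $2$ for a linear $S^8$-bundle over $S^8$, and order $4$ for the associated $\R P^8$-bundle.
\end{theorem}

So the conjecture fails as stated. Over compact bases it holds after inverting $2$, and it holds exactly if the fibers have odd dimension or the rank of $V$ is divisible by $4$. The case of virtual rank zero gives Lott's conjecture \cite{Lott} on the push-forward in secondary $K$-theory, in the form \cite[Conj.~1.1]{BT}.

As in Igusa's axiomatic approach \cite{IgAx}, both theorems come from a uniqueness result. The point is that the difference of the two sides is defined for \emph{all} bundles. We show that an additive invariant with this property is determined by its values on linear disc bundles, whatever the fundamental group and whatever the cohomology theory. The main inputs are Waldhausen's theorem on handlebodies \cite{WalM1, WalM2} and the gluing formula of Puchol, Zhang and Zhu \cite{PZZ1}. We do not obtain a formula for the Euler structure in Theorem \ref{A}, and we prove nothing new about Igusa--Klein torsion.

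\begin{nn}{\bf Organization of the paper.}
Section \ref{ADD} contains the uniqueness theorem. In \S\ref{LIN} we introduce the group in which the two torsions are compared, and in \S\ref{AN} we collect the properties of analytic torsion. Theorem \ref{A} is proved in \S\ref{SMOOTH} and formula (\ref{TIC}) in \S\ref{TR}. The order of the correction term is computed in \S\ref{CORR}.
\end{nn}

\section{Additive invariants}\label{ADD}

\begin{nn}{\bf $X$-bundles.}
Fix a compact connected smooth manifold $X$. Base spaces are compact manifolds, possibly with corners; up to homotopy these include all finite complexes. Corners of fibers are rounded. An \emph{$X$-bundle} is a smooth bundle $E\to B$ with compact fibers, possibly with boundary, together with a map $f\colon E\to X$ and a stable isomorphism $T^vE\cong f^*TX$. One example is $\uX=B\times X$. Another is $D(g^*TX)\to\tilde B\to B$, where $\tilde B\to B$ is a finite covering and $g\colon\tilde B\to X$. We call the latter \emph{disc bundles}.

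Let $\Gamma$ be a spectrum. An \emph{additive invariant} assigns to each $X$-bundle an element $\delta(E)\in\Gamma^0(B)$, with $\delta(\emptyset)=0$, so that:
\begin{itemize}
\item[(N)] $\delta$ is invariant under isomorphisms and commutes with pullbacks;
\item[(S)] $\delta(E\times I)=\delta(E)$;
\item[(A)] if $E=E_1\cup E_2$, where $E_0=E_1\cap E_2$ is a bicollar of a codimension $1$ subbundle transverse to the boundary, then $\delta(E)+\delta(E_0)=\delta(E_1)+\delta(E_2)$.
\end{itemize}
By (N), applied over $B\times I$, deforming the structure of an $X$-bundle does not change $\delta$.
\end{nn}

\begin{theorem}\label{RIGID}
An additive invariant which vanishes on disc bundles is zero.
\end{theorem}

For real cohomology it is enough to test disc bundles with $\tilde B=B$, since any finite covering becomes trivial over a finite covering of $B$.

For the rest of this section $\delta$ is as in the theorem. A \emph{map} of $X$-bundles is a fiberwise continuous map together with a homotopy making it a map over $X$. An $X$-bundle $Y$ with a map $\uX\to Y$ is called \emph{retractive}, and we put $\bar\delta(Y)=\delta(Y)-\delta(\uX)$.

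\begin{nn}{\bf Partitions.}
A partition \cite{WalM1}, \cite[\S2]{BDW} is given by a codimension $0$ submanifold $M\subset X\times I^n\times I$ which contains the slab $X\times I^n\times[0,\frac13]$, misses the top, and agrees with the slab near the sides. A family of partitions is a retractive $X$-bundle. Let $\PP^m_l(X\times I^n)$ be the component of the space of partitions containing the slab with $l$ trivial $m$-handles attached.

These spaces are related by three maps. Lower stabilization raises $n$ and replaces $M$ by a copy of $M\times I$. Upper stabilization raises $m$ and $n$ and replaces $M$ by $M\times I$ with a thickened copy of $X$ glued to each end. The third map adds a trivial handle. Let $\mathcal H(X)$ be the homotopy colimit.
\end{nn}

\begin{theorem}[Waldhausen]\label{WAL}
The map $C=\operatorname{hocolim}_l\,(X^l)_{h\Sigma_l}\to\mathcal H(X)$ which turns points into $0$-handles is an isomorphism on integral homology.
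\end{theorem}

Indeed, let $A^S$ be the stabilization of $A$-theory. By \cite{WalM1} the composition $\mathcal H(X)^+\to A(X)\to A^S(X)$ is an equivalence onto the base component. By \cite{WalM2} the composition $Q(X_+)\to A(X)\to A^S(X)$ is an equivalence. The statement above follows by the Barratt--Priddy--Quillen theorem.

\begin{lemma}\label{HANDLE}
If $M$ is a family of partitions in $\PP^m_l(X\times I^n)$ then $\bar\delta(M)=0$.
\end{lemma}

\begin{proof}
By (S) and (A), lower stabilization preserves $\bar\delta$ and upper stabilization changes its sign. A single trivial handle is an iterated stabilization of a $0$-handle, so adding it does not change $\bar\delta$. Thus $(-1)^m\bar\delta$ defines compatible elements $\delta_K\in\Gamma^0(K)$ for all finite complexes $K$ mapping to $\mathcal H(X)$. By hypothesis $\delta_K=0$ if the map factors through $C$.

Make $(\mathcal H(X),C)$ a CW pair. By Theorem \ref{WAL} the quotient is stably contractible. So any finite subcomplex $K$ lies in a finite subcomplex $K'$ for which $K_+\to K'/(K'\cap C)$ is stably null. The element $\delta_{K'}$ comes from this quotient, hence $\delta_K=0$.
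\end{proof}

\begin{lemma}\label{PUSH}
The homotopy pushout of maps of $X$-bundles $Y\leftarrow S\to Z$ is represented by an $X$-bundle $P$ with $\delta(P)=\delta(Y)+\delta(Z)-\delta(S)$.
\end{lemma}

\begin{proof}
For large $b$ deform $S\to Y$ to a fiberwise embedding in the interior of $Y\times I^b$. The two $X$-structures give a stable trivialization of the normal bundle, and so an actual one. We get a codimension $0$ embedding $S\times I^a\subset Y\times I^b$ which preserves $X$-structures up to homotopy. Do the same for $Z$, with the same $a$, and put
$$P=(Y\times I^b\times I)\cup(S\times I^a\times I)\cup(Z\times I^c\times I).$$
The two homotopies define the $X$-structure on the middle piece. Now cut along that piece and use (A) and (S).
\end{proof}

We say that a retractive $X$-bundle $Y$ has \emph{type $[m,c]$}, where $2\le m\le c$, if each pair $(Y_b,X)$ is $(m-1)$-connected and is homotopy equivalent to a finite relative CW complex of dimension at most $c$. Because of the retraction $\pi_1Y_b=\pi_1X$, and $\pi_m(Y_b,X)$ is the $m$-th homotopy group of the homotopy fiber of $Y_b\to X$. By the Hurewicz theorem it is a finitely generated $\Z[\pi_1X]$-module.

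\begin{lemma}\label{SPH}
If $Y$ has type $[m,m]$ then $\bar\delta(Y)=0$.
\end{lemma}

\begin{proof}
We may assume that $B$ is connected. As in Lemma \ref{PUSH}, use the map $\uX\to Y$ to glue $Y\times I^a$ onto the top of a slab, along a slightly shrunken copy of $X\times I^n$. For large $j$ the inclusion of the slab extends to a fiberwise embedding of the result in $X\times I^n\times I^j\times I$, whose first coordinate approximates $f$ and which puts $Y\times I^a$ above the level $\frac13$. The $X$-structure trivializes the normal bundle, in the standard way over the slab. Thickening, we obtain a family of partitions $M$ isomorphic to the product of $Y$ with a cube.

The module $\pi_m(M_b,X)$ is stably free. After adding trivial $m$-handles to the family it has a basis for which the Whitehead torsion of $(M_b,X)$ vanishes. Apply lower stabilization several times, so that the frontier of $M_b$ has the fundamental group of $X$ and general position applies. In one fiber represent this basis by disjoint embedded $m$-handles on the slab. They form a partition $M'\subset M_b$ which lies in $\PP^m_l$, again by general position. The inclusion is a simple homotopy equivalence, so $M'$ is isotopic to $M_b$ by the $s$-cobordism theorem. Hence the whole family lies in $\PP^m_l$, and Lemma \ref{HANDLE} applies.
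\end{proof}

We would like to reach this case by killing homotopy groups, as in Waldhausen's reduction of $A$-theory to spherical objects. Generators cannot be chosen continuously over $B$. The next lemma shows that they can be chosen after a harmless change of base.

\begin{lemma}\label{RES}
Let $Y$ have type $[m,c]$. There is a finite complex $B'$, a map $q\colon B'\to B$ injective on $\Gamma^0$, a family $M$ over $B'$ in some $\PP^m_l(X\times I^n)$, and a map of retractive $X$-bundles $M\to q^*Y$ which is onto on $\pi_m(-,X)$ in every fiber.
\end{lemma}

\begin{proof}
We may take $B$ connected, and replace $Y\to B\times X$ by a fibration with a section. Let $\mathcal A\to B$ be the fibration whose fiber $\mathcal A_b$ consists of pairs $(M,g)$, where
$$M\in\coprod_l\operatorname{colim}_n\PP^m_l(X\times I^n)$$
and $g\colon M\to Y_b$ is a map over $X$ given on the slab by the section. Let $\mathcal S\subset\mathcal A$ be the union of the components where $g$ is onto on $\pi_m(-,X)$. Juxtaposition along the first coordinate of $I^n$ is a fiberwise product on $\mathcal A$. It is homotopy associative and homotopy commutative on each fiber, and $\mathcal S$ is an ideal. Let $t$ be the section of $\mathcal A$ given by one trivial handle mapped through $X$.

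We claim that if $z\in\pi_0\mathcal S_b$, and $w\in\pi_0\mathcal A_b$ has $l$ handles, then
\begin{equation}\label{SLIDE}
zw=zt^l.
\end{equation}
Since $\PP^m_l$ is connected, $w$ is a product of elements with one handle, so let $l=1$. Write $z=(M,g)$. The element $w$ is given by some $\alpha\in\pi_m(Y_b,X)$, and $\alpha=g_*\beta$ for some $\beta$. For large $n$ the inclusion of the frontier in $M$ is highly connected, and so is the projection from the complement of $M$ to $X$. By general position the space of embedded core discs for a new $m$-handle on $M$ therefore agrees, in a range, with the space of maps $S^{m-1}\to M$ equipped with a nullhomotopy in $X$. The element $\beta$ is a loop in this space, based at the trivial attachment. Moving the handle around this loop induces the identity on $M$ and changes the class of the new handle by $\pm\beta$. With the right direction this replaces $\alpha$ by $0$, which proves (\ref{SLIDE}).

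If $z,z'\in\pi_0\mathcal S_b$ both have $l$ handles then $zt^l=zz'=z't^l$. So some component of $\mathcal S_b$ is fixed by monodromy, and $\mathcal S$ has a section over the $1$-skeleton of $B$.

Suppose now that $x$ is a section over the $j$-skeleton, $j\ge1$, of the family of spectra $\Sigma^\infty(\mathcal S_b)_+$, and that its value at each point is the class of a single component $z$ with $l$ handles. Put
$$x'=3t^lx^2-2x^3.$$
This is the usual polynomial for lifting idempotents, applied to $x/t^l$. On the boundary of a $(j+1)$-cell $x$ becomes an element $z+o$ of the commutative ring
$$\pi_0^s(\mathcal A_{b+})\oplus\pi_j^s(\mathcal A_{b+}).$$
The second summand has square zero, and $o$ is the obstruction to extending $x$ over the cell. By (\ref{SLIDE}) we have $z^2=zt^l$, so $x'$ becomes
$$3t^lz^2-2z^3+6(t^lz-z^2)o=z^3 .$$
Thus $x'$ extends over the $(j+1)$-skeleton, and its values are again single components.

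By induction we obtain a section over $B$. It defines a stable map $B_+\to\mathcal S_+$. The composition with the projection to $B_+$ is multiplication by a stable cohomotopy class of degree one, and so is an equivalence. The stable map factors through a finite subcomplex $B'$ of $\mathcal S$, which has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RIGID}]
We have $\delta(E)=\bar\delta(E\sqcup\uX)$. By Lemma \ref{PUSH}, suspension over $X$ changes the sign of $\bar\delta$, and two suspensions give a bundle of type $[2,c]$ for some $c$. We show by descending induction on $m$ that $\bar\delta$ vanishes on bundles $Y$ of type $[m,c]$. The case $m=c$ is Lemma \ref{SPH}. For $m<c$ choose $M\to q^*Y$ as in Lemma \ref{RES}. The homotopy pushout $P$ of $\uX\leftarrow M\to q^*Y$ has type $[m+1,c]$. So $q^*\bar\delta(Y)=\bar\delta(P)+\bar\delta(M)=0$, and $\bar\delta(Y)=0$.
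\end{proof}

\section{Linearization}\label{LIN}

\begin{nn}{\bf The regulator.}\label{REG}
Fix $k$, and write $\omega(W)$ for the part of degree $2k+1$ of the Kamber--Tondeur form of a flat bundle $W$ with metric $h$. It is a constant multiple of $\operatorname{tr}(h^{-1}\nabla h)^{2k+1}$. Let $L$ be the simplicial vector space of closed $(2k+1)$-forms on simplices, a model of $K(\R,2k+1)$. A closed $(2k+1)$-form on $B$ gives a point of $\Map(B,L)$. Homotopy classes of paths from $\alpha$ to $\alpha'$ correspond to primitives of $\alpha'-\alpha$ modulo exact forms.

We construct the regulator by the method of \cite{BT}. Vector spaces with a family of metrics parametrized by a simplex form a simplicial symmetric monoidal groupoid, with realization $\coprod BGL_n(\C)^\delta$. The form $\omega$ is a strictly additive map from this groupoid to $L$. Group completion gives an infinite loop map $r\colon K(\C)\to L$. For each metrized flat bundle $W$ it also gives a natural and additive path $\theta_W$ from $r\circ[W]$ to $\omega(W)$.
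\end{nn}

\begin{nn}{\bf The group $G(B)$.}
From now on $k\ge1$ unless stated otherwise. Let $\KK(B)$ be the $K$-theory space of the stable $\infty$-category of locally constant families of perfect $\C$-complexes over $B$. Consider the composition
$$\rho\colon\KK(B)\to\Map(B,K(\C))\to\Map(B,L).$$
Let $G(B)$ be the group of homotopy classes of triples $(x,\alpha,\gamma)$, where $x\in\KK(B)$, $\alpha$ is a closed form called the \emph{curvature} and kept fixed by homotopies, and $\gamma$ is a path from $\rho x$ to $\alpha$. This is a variant of a group of Lott \cite{Lott}. There is an exact sequence
$$\pi_1\KK(B)\to\Omega^{2k}(B)/\operatorname{im}d\xrightarrow{\ a\ }G(B)\to\pi_0\KK(B)\to0 .$$
As in differential cohomology we have a \emph{homotopy formula}: the two ends of an element of $G(B\times I)$ differ by $a$ of the integral of its curvature over $I$. A metrized flat bundle has the class $[W]=(W,\omega(W),\theta_W)$.
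\end{nn}

\begin{lemma}\label{G}
{\rm(i)} The map $a$ is injective and $G(B)$ is torsion free.

{\rm(ii)} If $W^\bullet$ is an exact complex of metrized flat bundles, with torsion form $T$ \cite[Def.~2.20]{BL}, then $\sum(-1)^i[W^i]=a(T)$.
\end{lemma}

Part (ii) is Lott's relation, proved for number rings in \cite{BT} by another argument.

\begin{proof}
(i) Our category has a bounded $t$-structure, whose heart is the finite length category of flat bundles. By the theorem of the heart \cite{Bar} and d\'evissage \cite{Qui}, $\pi_i\KK(B)=\bigoplus_SK_i(\C)$, where $S$ runs over the irreducible flat bundles. So $\pi_0$ is free, and $\pi_1$ is generated by scalar automorphisms of the bundles $S$. The image of such a generator is the integral over $S^1$ of the Kamber--Tondeur form of its mapping torus. For a suitable metric this form is a multiple of $\operatorname{tr}(\vartheta+c\,dt)^{2k+1}$, where $\vartheta=h^{-1}\nabla h$ comes from $B$ and $c$ is a scalar. It has no $dt$ term, since $\operatorname{tr}\vartheta^{2k}=0$. The same computation shows that multiplying a metric by a constant does not change $[W]$.

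(ii) By (i) the two sides differ by $a(c)$ for a unique $c\in H^{2k}(B;\R)$. This class is natural, hence independent of the metrics. So it is a characteristic class for the discrete automorphism group of an exact complex of vector spaces. If $Z^i$ are the cycles, this group is $\Lambda\ltimes U$, where $\Lambda=\prod GL(Z^i)$ and $U=\bigoplus\operatorname{Hom}(Z^{i+1},Z^i)$. A central element of $\Lambda$ acts on $U$ by $2$, and so on $H_j(U;\mathbb Q)$ by $2^j$. Therefore $H_*(\Lambda;H_j(U;\mathbb Q))=0$ for $j>0$, and $c$ is detected on $\Lambda$, that is, on split complexes. For these, with split metrics, both sides vanish.
\end{proof}

\section{Analytic torsion}\label{AN}

\begin{nn}{\bf Closed fibers.}
Fix a metrized flat bundle $F$ on $X$, with $\dim X\ge2$. A \emph{geometry} on an $X$-bundle is a vertical metric together with a horizontal distribution. We require that the geometry and the map $f$ have product form near the fiberwise boundary $\partial E$, and near any hypersurface along which we cut. For closed fibers put
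$$\an(E)=\sum(-1)^i[H^i]+a(\TT(E;f^*F))\in G(B).$$
This is natural in $B$, and its curvature is $\int_{E/B}e\wedge f^*\omega(F)$. We need three facts.

\smallskip
(a) \emph{Cutting and pasting.} If $A,A',C,C'$ have the same boundary, then
$$\an(A\cup C)+\an(A'\cup C')=\an(A\cup C')+\an(A'\cup C).$$
Indeed, for a decomposition as in (A) of a bundle with closed fibers, \cite[Thm.~0.1]{PZZ1} says that $\TT(E)-\TT(E_1)-\TT(E_2)+\TT(E_0)+T$ is exact. Here absolute boundary conditions are used, and $T$ is the torsion form of the Mayer--Vietoris sequence. By Lemma \ref{G}(ii) this writes $\an(E)$ as a sum of three terms depending on $E_1$, $E_2$ and $E_0$ separately.

\smallskip
(b) \emph{Products.} For a closed Riemannian manifold $\Sigma$ we have $\an(E\times\Sigma)=\chi(\Sigma)\an(E)$. Tensoring the coefficients with a flat bundle $W$ from $B$ multiplies $\TT$ by $\rk W$. In both cases the operator exponentiated in the definition of $\TT$ is a sum of two commuting terms, and the supertrace of the exponential of either term is a constant, the Euler characteristic \cite[\S\S I, III]{BL}.

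\smallskip
(c) \emph{Spheres.} For a Euclidean bundle $\xi$ of rank $n\ge2$, the torsion of $S(\xi)$ with constant coefficients is $2\JJ(\xi)$ for even $n$ and $0$ for odd $n$. See \cite{Bun, BisG} and \cite[\S3]{Goe}; the nonorientable case follows by passing to a double covering of $B$.
\end{nn}

\begin{nn}{\bf Fibers with boundary.}
Following Igusa \cite{IgAx} we use the fiberwise double $DE$, and put
$$\an(E)=\tfrac12\big(\an(DE)+\an(\partial E)\big).$$
The sum lies over twice the class of the fiberwise cohomology of $E$, so it has a unique half by Lemma \ref{G}(i). The curvature of $\an(E)$ is $\Phi_E\,\omega(F)$, where
$$\Phi_E\colon\Omega^*(X)\to\Omega^*(B),\qquad\Phi_E\alpha=\int_{E/B}e\wedge f^*\alpha+\frac12\int_{\partial E/B}e\wedge f^*\alpha .$$

For the axioms (S) and (A) we choose geometries as follows. We model $E\times I$ by $E^+=(E\times I)\cup(\partial E\times\Sigma)$, where $\Sigma$ is a half disc with a metric of product form near both sides. In (A), cut $E$ into two pieces along the hypersurface $N$. Let the \emph{cap} be $N\times I$ with the corner at one end rounded, with any geometry extending that of $N$ at the other end. We obtain $E_1$ and $E_2$ by adding a cap to each piece, and $E_0$ by gluing two caps. Thus $E\sqcup E_0$ and $E_1\sqcup E_2$ are assembled from the same four pieces.
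\end{nn}

\begin{lemma}\label{ANAX}
With these geometries both $\an$ and $\Phi$ satisfy the identities {\rm(S)} and {\rm(A)}. For a disc bundle $E=D(\xi)$, $\xi=g^*TX$, over a covering $\pi\colon\tilde B\to B$ we have $\Phi_E=\pi_*g^*$ and
$$\an(E)=[\pi_*g^*F]+a(\rk F\cdot\pi_*\JJ(\xi)).$$
\end{lemma}

\begin{proof}
The doubles of $E\sqcup E_0$ and $E_1\sqcup E_2$ differ by cutting and pasting, and so do their boundaries. This gives (A). Next, $DE^+=(E\times S^1)\cup(\partial E\times D^2)$, so by (a) and (b)
$$2\an(DE^+)=\an(DE\times S^1)+\an(\partial E\times S^2)=2\an(\partial E).$$
The bundle $\partial E^+$ is $DE$ with a longer neck. By (a) the extra length can be moved to a copy of $\partial E\times S^1$, so $\an(\partial E^+)=\an(DE)$ by (b). This gives (S). The same arguments apply to $\Phi$.

For the last claim let $\tilde B=B$ and $W=g^*F$. By (b) and (c)
$$\an(S(\xi))=[W]-(-1)^n[W\otimes o(\xi)]+(1+(-1)^n)\,a(\rk W\cdot\JJ(\xi)),$$
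where $o(\xi)$ is the orientation line. The curvature is $\chi(S^{n-1})\omega(W)$ for every geometry, so by the homotopy formula the geometry does not matter. Now average the formulas for $\xi$ and $\xi\oplus\R$. For general $\tilde B$ each term is summed over the sheets.
\end{proof}

\section{Smooth torsion}\label{SMOOTH}

\begin{nn}{\bf The torsion form.}
We write $Q(X_+)$ for the partition model, denoted $\tilde Q(X_+)$ in \cite[\S3]{BDW}. It is an infinite loop space under juxtaposition. By Waldhausen's theorem it is freely generated by the map $i\colon X\to Q(X_+)$ which sends a point to a small $0$-handle \cite[\S\S2, 4]{BDW}.

Let $\lambda_F\colon Q(X_+)\to K(\C)$ be the infinite loop map given by cochains of partitions, relative to the slab, with coefficients in $F$. In \cite[\S5]{BDW} chains are used instead. The two versions are exchanged by passing to antiduals, which only changes the sign of $\omega$. The map $\lambda_Fi$ classifies $F$, so $r\lambda_F$ is the infinite loop extension of $r\circ[F]$.

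Let $E$ be an $X$-bundle with a geometry. As in Lemma \ref{PUSH}, its structure determines a fiberwise codimension $0$ embedding of $E\times I^a$ in $X\times I^n\times(\frac13,1)$, unique up to isotopy and stabilization. Adding the slab we get a family of partitions, hence a map $\langle E\rangle\colon B\to Q(X_+)$. This is a stable map from $B$ to $X$. It induces a chain map $\langle E\rangle^*\colon\Omega^*(X)\to\Omega^*(B)$, determined up to a preferred chain homotopy.

An \emph{Euler structure} on $E$ is a homotopy class of chain homotopies from $\langle E\rangle^*$ to $\Phi_E$. We will see that Euler structures exist. They then form an affine space over $\prod_j\operatorname{Hom}(H^{j+1}(X;\R),H^j(B;\R))$, which for $B$ a point is $H_1(X;\R)$, as in \cite{BH}. The path $\theta_F$ and an Euler structure give a path
$$\rho\,C^*(E/B;F)\simeq r\lambda_F\langle E\rangle\simeq\langle E\rangle^*\omega(F)\simeq\Phi_E\,\omega(F),$$
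and so an element $\sm(E;F)\in G(B)$. Changing the Euler structure by a linear map $\ell$ changes this element by $a(\ell[\omega(F)])$.

Now let $p\colon E\to B$ be as in the introduction. Let $\nu$ be the normal bundle of $B$ in a large Euclidean space and take $X=D(p^*\nu)\simeq E$. The zero section makes $E$ an $X$-bundle. The transfer $p^!$ of \cite[\S4]{BDW} sends $b$ to the preimage of a small disc around $b$. Pulling partitions back along $X\to E$ is an equivalence $Q(E_+)\to Q(X_+)$ compatible with $i$ and $\lambda_F$. It sends that preimage to $E_b\times D(T_bB)\times D(\nu_b)$, so it carries $p^!$ to $\langle E\rangle$. We define the \emph{smooth torsion form}, in each degree $2k>0$, by
$$\sm(E;F)=\sum(-1)^i[H^i]+a(\tau^s(p;F)).$$
By Lemma \ref{G}(i) this determines it modulo exact forms.
\end{nn}

\begin{remark}
If the metric of $F$ is flat then $\omega(F)=0$, so $r\lambda_F$ has a preferred nullhomotopy. This defines a class of degree $2k$ on the homotopy fiber $\mathrm{Wh}_F(E)$ of $\lambda_F$. For acyclic fibers $\tau^s$ is, up to sign, the pullback of this class along the torsion map of \cite[\S6]{BDW}. For unipotent bundles and constant coefficients, the contraction used there is built from exact sequences and quasi-isomorphisms of families, so it comes from a path in $\KK(B)$. Thus, up to the sign and scale of the Borel classes, the class of \cite[\S7]{BDW} is the unique $c$ with $\sm(E;\C)=\chi(E_b)[\C]+a(c)$.
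\end{remark}

\begin{proof}[Proof of Theorem \ref{A}]
We first consider arbitrary $X$-bundles. In the situation of (A), the flags $\emptyset\subset E_1\subset E$ and $\emptyset\subset E_0\subset E_2$, enlarged by the slab, are families of $2$-simplices in the construction of $Q(X_+)$ in \cite[\S2]{BDW}. The excision $(E_0\subset E_2)\to(E_1\subset E)$ is a family of morphisms there. Together they give a homotopy
\begin{equation}\label{HTPY}
\langle E\rangle+\langle E_0\rangle\simeq\langle E_1\rangle+\langle E_2\rangle .
\end{equation}
Lower stabilization gives a homotopy $\langle E\times I\rangle\simeq\langle E\rangle$. The images of both homotopies under $\lambda_F$ are built from exact sequences and quasi-isomorphisms of families, so they lift to $\KK(B)$. Finally, $\langle D(g^*TX)\rangle=ig$ for $g\colon B\to X$.

For a closed form $\alpha$ on $X$, these facts and Lemma \ref{ANAX} show that $[\langle E\rangle^*\alpha-\Phi_E\alpha]$ is an additive invariant vanishing on disc bundles. It is zero by Theorem \ref{RIGID}. So Euler structures exist.

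The elements $\an(E;F)$ and $\sm(E;F)$ have the same curvature and the same image in $\pi_0\KK(B)$. Hence there is a unique $\delta(E;F)\in H^{2k}(B;\R)$ with
$$\an(E;F)-\sm(E;F)=a\big(\delta(E;F)+\rk F\cdot\Phi_E\JJ(TX)\big).$$
This class is natural if geometries, embeddings and Euler structures are pulled back. Choose Euler structures on $E_0,E_1,E_2$, and give $E$ the one determined by (\ref{HTPY}) and the identity $\Phi_E+\Phi_{E_0}=\Phi_{E_1}+\Phi_{E_2}$. Then $\sm$ satisfies (A) for all $F$ at once. By Lemma \ref{ANAX} so does $\delta(-;F)$. The same reasoning gives (S). On $D(g^*TX)$ the tautological Euler structure gives $\sm=[g^*F]$, and so $\delta=0$.

Suppose that $\sum c_j[\omega(F_j)]=0$ in $H^{2k+1}(X;\R)$, with $c_j\in\R$. Then $\sum c_j\delta(E;F_j)$ does not depend on the Euler structure. By naturality over $B\times I$ it does not depend on the geometry or the embedding either. It is therefore an additive invariant vanishing on disc bundles, and it is zero by Theorem \ref{RIGID}.

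For a fixed bundle and Euler structure this says that there is a linear map $\ell\colon H^{2k+1}(X;\R)\to H^{2k}(B;\R)$ with $\delta(E;F)=\ell[\omega(F)]$ for all $F$. Changing the Euler structure by these maps, for all $k\ge 1$, makes every $\delta(E;F)$ vanish.
\end{proof}

\section{Transfer}\label{TR}

\begin{nn}{\bf Differential $K$-theory.}\label{DIFFK}
The regulators of \ref{REG}, for all $k\ge0$ and all embeddings $v\colon R\to\C$, give a map $KR\to\prod_{v,k}\Sigma^{2k+1}H\R$. Let $\widehat{KR}{}^0(B)$ be the associated Hopkins--Singer group \cite{HS}. It is defined like $G(B)$, with $\Map(B,K(R))$ in place of $\KK(B)$. In \cite{BG} the odd degree coefficients are cut down to the direct summand $K_{\mathrm{odd}}(R)\otimes\R$, and our identities project to theirs. In (\ref{TIC}) the class $\JJ$ is placed at every $v$.

A local system $V$ of finitely generated $R$-modules is a family of perfect complexes, and the paths $\theta$ of its complexifications $V_v$ define $\cyc(V)$. This is the cycle map in the form given in \cite{BT}, extended from projective modules compatibly with resolutions.

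Let $\widehat K(B)$ be the group defined using only $k\ge1$. It is the quotient of $\widehat{KR}{}^0(B)$ by the image of the $0$-forms. Its elements of zero curvature form the group $\bar K^0(B)$, where $\bar K$ is the fiber of $KR\to\prod_{v,\,k\ge1}\Sigma^{2k+1}H\R$.
\end{nn}

\begin{lemma}\label{PRINC}
A linear relation between cycle classes and forms holds in $\widehat K(B)$ provided that it holds in the Grothendieck group of local systems of finitely generated $R$-modules, and in $G(B)$ for all $v$ and all $k\ge1$.
\end{lemma}

\begin{proof}
Realize the first relation by a path in the $K$-theory of families of perfect $R$-complexes. This path writes the difference of the two sides as $a(\gamma)$. Its complexifications write the differences in $G(B)$ as $a$ of the components of $\gamma$. These are exact by Lemma \ref{G}(i).
\end{proof}

\begin{nn}{\bf Vector fields.}
We extend $\htr$ to fibers with boundary. Let $W\to B$ be an open part of a bundle, with a vertical metric. Let $U$ be a Thom form of $T^vW$ supported in the unit disc bundle, and $s$ a vertical vector field for which $\{|s|\le1\}$ is compact. Embed $W$ fiberwise in $B\times\R^n$, with tubular neighborhood $\nu$ and Thom form $U_\nu$. Then $u=U_\nu\wedge U$ is a Thom form of $\nu\oplus T^vW=W\times\R^n$.

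Let $x$ be a differential class on $W$ with curvature $\alpha$. By the suspension isomorphism there is a unique class $x\times u$ of degree $n$, supported in the disc bundle of $W\times\R^n$, with curvature $\alpha\wedge u$ and with integral $x$ over $\R^n$. Pull it back along $\mathrm{id}\oplus s\colon\nu\to\nu\oplus T^vW$, extend by zero, and put
$$\htr_{s,U}(x)=\int_{\R^n}(\mathrm{id}\oplus s)^*(x\times u).$$
The curvature is $\int_{W/B}s^*U\wedge\alpha$. So, by the homotopy formula, the class does not depend on the embedding or on $U_\nu$. It depends only on a neighborhood of $\{|s|\le1\}$, and it is additive for disjoint unions. Along a path of data $(s,U)$ it changes by
\begin{equation}\label{VAR}
a\Big(\int_I\int_{W/B}s^*U\wedge\alpha\Big).
\end{equation}

For an $X$-bundle $E$ with a geometry and fibers of dimension $d$ we use the following \emph{standard data}. The form $U$ is obtained by the Chern--Weil construction from an $O(d)$-equivariant Thom form of $\R^d$ \cite{MQ}. The field $s$ vanishes off the boundary collar. On the collar it is a multiple of the outward normal, depending only on the normal coordinate and growing to length $2$. We call the resulting map $\htr_E$. For closed fibers $s=0$, and this is the transfer of \cite[\S4]{BG}. By reflection symmetry the integral of $s^*U$ across the collar is half the Euler form of $\partial E$. So $\htr_Ef^*$ acts on curvatures by $\Phi_E$.
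\end{nn}

\begin{lemma}\label{TRAX}
Let $V$ be a metrized local system on $X$. With the geometries of Section \ref{AN}, the class $\htr_Ef^*\cyc(V)$ satisfies the identities {\rm(S)} and {\rm(A)}. On a disc bundle it equals $\cyc(\pi_*g^*V)$.
\end{lemma}

\begin{proof}
(A) Both $E\sqcup E_0$ and $E_1\sqcup E_2$ are glued along two copies of $N$. Near each copy add to $s$ a multiple of the normal field of $N$, which has length $2$ on $N$. The variation (\ref{VAR}) is the same for both gluings. Afterwards $\{|s|\le1\}$ misses the copies of $N$, and both sides are the sum of the same four contributions.

(S) Give $E\times I$ the product of the standard data on $E$ and on $I$. For these data the construction is the suspension of the one for $E$, so it gives the same class. It remains to compare them with the standard data on $E^+$.

Let $E^\circ$ be the complement of the collar in $E$. Identify the interiors of $E^+$ and $E\times I$ by a diffeomorphism which moves only the last two coordinates of $\partial E\times I\times I$. This bundle is the union of two regions $W'\times\Sigma$, namely $E^\circ\times I$ and $\partial E\times I^2$. Let $d'$ be the fiber dimension of $W'$. On each region $\alpha$ comes from $W'$, and both sets of data have the following form: $s$ is a field on $\Sigma$, and $U$ is the Chern--Weil image of an $O(d')$-equivariant Thom form of $\R^{d'}\oplus T\Sigma$. Both fields point outward, so the two sets are joined by a path of data of this form.

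Along such a path the integral of $s^*U$ over $I\times\Sigma$ has degree $d'-1$. It is a polynomial in the curvature of $T^vW'$ which transforms under $O(d')$ by the determinant. Any such polynomial is divisible by the Pfaffian, which has degree $d'$ as a form and is zero for odd $d'$. Hence (\ref{VAR}) vanishes.

On a disc bundle $\alpha$ comes from $\tilde B$, and (\ref{VAR}) vanishes for degree reasons. So we may take $s$ radial, and the construction becomes a suspension of the one for $\pi\colon\tilde B\to B$. The transfer of a finite covering is given by the $E_\infty$-structure \cite[Ch.~4]{AdILS}. Thus, for $V'=g^*V$, there is a homotopy $\mathrm{tr}^*[V']\simeq[\pi_*V']$ which is natural in $B$, and which is the additivity homotopy when $\pi$ is trivial. It writes $\htr\,\cyc(V')-\cyc(\pi_*V')$ as $a(c)$, for a real cohomology class $c$ natural in $B$. Since $\theta$ is additive, $c=0$ for trivial coverings. Passing to a finite covering of $B$ we get $c=0$ in general.
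\end{proof}

\begin{proof}[Proof of formula (\ref{TIC})]
Take $X$ as in Section \ref{SMOOTH} and extend $V$ over it. For any $X$-bundle $E$ with a geometry, choose metrics on the fiberwise cohomology $H^i$ of $V$. Define forms $\TT_v$ by $\an(E;V_v)=\sum(-1)^i[H^i_v]+a(\TT_v)$, and put
$$\han(E)=\sum(-1)^i\cyc(H^i)+a((\TT_v)_v)\in\widehat K(B).$$
By Lemma \ref{PRINC} this does not depend on the chosen metrics, and for closed fibers it is the class of the introduction. The element
$$\delta(E)=\han(E)-\htr_Ef^*\cyc(V)-a(\rk V\cdot\Phi_E\JJ(TX))$$
has zero curvature. So it lies in $\bar K^0(B)$ and is independent of the geometry. Lemmas \ref{ANAX}, \ref{PRINC} and \ref{TRAX}, with the Mayer--Vietoris sequence, show that it is an additive invariant vanishing on disc bundles. Theorem \ref{RIGID}, with $\Gamma=\bar K$, gives (\ref{TIC}) in $\widehat K(B)$.

In $\widehat{KR}{}^0(B)$ the two sides of (\ref{TIC}) now differ by $a$ of a constant $0$-form. So we may assume that $B$ is a point, and we may choose the metrics freely. Take a Morse--Smale gradient field $s$, and metrics on $V$ which are flat near its zeros. For large $t$ the class $\htr_{ts,U}\cyc(V)$ is the alternating sum of the cycle classes of the terms of the Thom--Smale complex. For $k=0$ the paths $\theta$ measure logarithms of volumes. So this sum is $\sum(-1)^i\cyc(H^i)$ plus $a$ of the logarithmic Milnor torsion. The variation (\ref{VAR}) from $0$ to $ts$ is the integral of the degree one part of $\omega(V)$ against the Mathai--Quillen current of $s$. The Bismut--Zhang theorem \cite[Thm.~0.2]{BZ} identifies this integral with the difference of the logarithmic Milnor and Ray--Singer torsions. This is (\ref{TIC}) over a point.
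\end{proof}

\section{The correction term}\label{CORR}

We now prove the remaining assertions of Theorem \ref{B}.

\begin{nn}{\bf Sphere bundles.}
Let $R=V=\Z$. The class $\cyc(\Z)$ has zero curvature and is represented by a lift $\iota\colon\mathbb S\to\bar K$ of the unit of $K\Z$. On such classes $\htr$ is the usual Becker--Gottlieb transfer.

Let $\xi$ be an oriented bundle of even positive rank, and let $E=S(\xi\oplus\R)$. Its cohomology is constant and its analytic torsion vanishes, so $\han(E)=2\iota$. The gradient of the height function has two zeros in each fiber, with derivatives $\pm\mathrm{id}_\xi$. Hence in stable cohomotopy $\mathrm{tr}^*1=1+j(\xi)$, where $j(\xi)$ is the self map of the trivial sphere bundle induced by $-\mathrm{id}_\xi\oplus\mathrm{id}_{\xi^\perp}$. Since $T^vE$ is stably the pullback of $\xi$, formula (\ref{TIC}) becomes
\begin{equation}\label{SPHERE}
a(2\JJ(\xi))=\iota_*(1-j(\xi))\in\bar K^0(B).
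\end{equation}

For any real bundle $\xi$, the map $-\mathrm{id}$ of $\xi\oplus\xi$ is homotopic to the identity through automorphisms. So (\ref{SPHERE}) gives $a(4\JJ(\xi))=0$. This means that $4\JJ(\xi)$ is the regulator of an element of $K\Z^{-1}(B)$; there is no term of degree zero, as $K_1(\Z)$ is finite. Given any bundle $p$, apply this to $T^vE$ over $E$, take the transfer, and extend scalars to $R$. It follows that $4$ annihilates the right hand side of (\ref{TIC}).

Now let $\xi$ be the Hopf bundle of rank $8$ over $S^8$. The automorphism $-\mathrm{id}_\xi$ represents $\eta[\xi]\in KO^{-1}(S^8)$, the generator of $\pi_8O$. Its image under the $J$-homomorphism is $j(\xi)-1=\eta\sigma\in\pi_8\mathbb S$ \cite{AdJ}. The correction term is $a(2\JJ(\xi))$ for $S(\xi\oplus\R)$, and $a(\JJ(\xi))$ for its quotient by the antipodal map. By (\ref{SPHERE}) and the next lemma these have orders $2$ and $4$. The appearance of $\eta$ here is an instance of \cite{BW}, and the choice of dimension was suggested by the computations in \cite{Rog}.
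\end{nn}

\begin{lemma}
The element $\iota_*(\eta\sigma)\in\pi_8\bar K$ is not zero.
\end{lemma}

\begin{proof}
Suppose that it is zero. Choose $y\in\pi_9(\mathbb S;\Z/2)$ with Bockstein $\eta\sigma$. Then $\iota_*y$ is the reduction of an integral class. So the image of $y$ in $K_9(\Z;\Z/2)$ is the reduction of an element with zero regulator, which is a torsion element by \cite{Bor}. The $2$-primary torsion of $K_9(\Z)$ is $\Z/2$ \cite{RW}. It is generated by the image of Adams' element $\mu\in\pi_9\mathbb S$, since $\mu$ is detected in $\pi_9KO$ \cite{AdJ} and the unit of $KO$ factors through $K\Z$. After changing $y$ by $\mu$ if necessary, $y$ maps to zero in $K_9(\Z;\Z/2)$.

Let $JO$ and $JU$ be the fibers of $\psi^3-1$ on the $2$-completions of $KO$ and $KU$, with boundary maps $\partial$. By Quillen's computation of $K(\mathbb F_3)$, in its infinite loop form \cite[Ch.~VIII]{May}, the unit of $JU$ also factors through $K\Z$. So $y$ maps to zero in the mod $2$ homotopy of both $KO$ and $JU$.

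The first fact shows that the image of $y$ in $\pi_9(JO;\Z/2)$ is $\partial w$ for some $w\in\pi_{10}(KO;\Z/2)$. The element $\eta\sigma$ is nonzero in $\pi_8JO$, where it is the boundary of the generator of $\pi_9KO$. Hence $w$ has nonzero Bockstein. The kernel of complexification on $\pi_{10}(KO;\Z/2)$ is $\eta\cdot\pi_9(KO;\Z/2)$. It consists of reductions of integral classes, because $\pi_8KO$ is torsion free. So the complexification $w_\C$ is not zero. Since $3^5-1$ is even, $\partial$ is injective on $\pi_{10}(KU;\Z/2)$. Thus the image $\partial w_\C$ of $y$ in $\pi_9(JU;\Z/2)$ is not zero, which contradicts the second fact.
\end{proof}

This lemma and the two computations preceding (\ref{SPHERE}) already disprove the transfer index conjecture, independently of Theorem \ref{RIGID}.

\end{document}
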